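\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\ind}{\mathop{\ooalign{\hfil$\vert$\hfil\cr\hfil\raisebox{-0.8ex}{$\smile$}\hfil\cr}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\title{On simple fields and division rings of positive characteristic}
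\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinite fields whose first-order theory is simple, which are conjectured to be bounded and pseudo-algebraically closed. In positive characteristic we prove that such a field has trivial Brauer group, projective absolute Galois group, and only finitely many solvable extensions of each degree. It follows that every division ring of positive characteristic with a simple theory is commutative. We also show that, outside of a non-generic set, all separable polynomials of a given degree split in a single finite extension. No assumption of supersimplicity, largeness or perfection is made. The main step shows that a counterexample would define all powers of the Frobenius map by one formula, and this violates a chain condition.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest programs in model theory asks which fields can be defined in a structure that has a good notion of independence. Infinite $\aleph_0$-stable fields are algebraically closed \cite{Mac}, and so are infinite superstable division rings \cite{CS}. For the much larger class of simple theories the expected answer is the following. (Throughout, the word \emph{simple} applied to a field or a division ring refers to its first-order theory.)

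\begin{conj}\label{conj: simple}
Every infinite simple field is bounded and PAC.
\end{conj}

A field is \emph{bounded} if it has finitely many separable extensions of each degree, and \emph{PAC} if every geometrically integral variety over it has a rational point. A PAC field is simple exactly when it is bounded \cite{CP, Cha}. Since PAC fields have trivial Brauer group, Conjecture \ref{conj: simple} has several concrete algebraic consequences, which serve as tests for it.

\begin{problem}\label{prob: main}
Does every infinite simple field have trivial Brauer group? Does it have only finitely many Kummer extensions of each degree? Is every simple division ring commutative?
\end{problem}

In the supersimple case the answers are positive. Boundedness follows from an argument of Pillay and Poizat \cite{PP}, and the statements on Brauer groups and division rings are due to Pillay, Scanlon and Wagner \cite{PSW}. These proofs use an ordinal-valued rank to show that the image of $K^n$ under a finite-to-one map to $K^n$ is generic. This principle fails in simple theories, as one sees from the map $x\mapsto x^p$ on an imperfect separably closed field.

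Beyond the supersimple case, the closest results we know of are the following. Kaplan, Scanlon and Wagner proved that a simple field has only finitely many Artin--Schreier extensions \cite{KSW}. Milliet proved that a simple division ring of positive characteristic has finite dimension over its center \cite{Mil}. Pillay and Walsberg proved that a simple field which is \emph{large} in the sense of Pop is bounded, and that its Brauer group is trivial if it is also perfect \cite{PW}.

In this article we solve Problem \ref{prob: main} in positive characteristic. Call a set $X\subseteq K^n$ \emph{sparse} if there is some $s$ such that, for every $N$, one can find $h_1,\ldots,h_N\in K^n$ with no point lying in $s$ of the translates $h_i+X$. For definable sets in a simple theory this means that $X$ is not generic.

\begin{theorem}\label{thm: main}
Let $K$ be an infinite field of characteristic $p>0$ definable in a structure with a simple theory.
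\begin{enumerate}
\item The Brauer group of every finite extension of $K$ is trivial, and the absolute Galois group of $K$ is projective.
\item The group $K^\times/K^{\times m}$ is finite for every $m$ prime to $p$, and $K$ has only finitely many solvable Galois extensions of each degree.
\item For every $n$ there is a finite Galois extension $L/K$ such that the monic separable polynomials of degree $n$ which do not split in $L$ form a sparse subset of $K^n$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor: division}
Every simple division ring of positive characteristic is commutative.
\end{cor}

We do not prove Conjecture \ref{conj: simple} itself. Part (3) stops short of boundedness because of the sparse exceptional set (see Remark \ref{rem: gap}), and the PAC property is not established.

The proof has a parallel in the work of Chernikov and Hempel on $n$-dependent fields \cite[Section 3]{CH}, which builds on \cite{KSW}. There a chain condition is applied to the groups $a\cdot\wp(K)$, where $\wp=\phi-\mathrm{id}$, the map $\phi$ is the Frobenius, and the parameters $a$ are placed in the largest perfect subfield of a saturated model. These groups only detect extensions of degree $p$. To reach the other degrees we apply a chain condition to their multiplicative counterparts, the images of the maps
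$$x\longmapsto \phi^j(x)/x,\qquad j\geq 1.$$
The difficulty is that these images, the groups of $(p^j-1)$-th powers, have no reason to form a uniformly definable family. We show that they do form one in any counterexample to Theorem \ref{thm: main}(3).

We now describe the organization of the paper. Section \ref{sec: prelim} collects what we need about generic elements and transfers them to the largest perfect subfield.

Section \ref{sec: Frob} contains the main step. Applying $\phi$ to the coefficients of a separable polynomial does not change its splitting field. On the other hand, if generic polynomials had infinitely many splitting fields, then an element $a$ could be recovered from finitely many splitting fields attached to it. Together these two facts let one formula compute $\phi^j(a)$ from $a$ for all $j$ (Proposition \ref{prop: Frobenius}). The required finiteness comes from a stabilization along an indiscernible sequence, as in the proof of the Composition Lemma of \cite{CH}, although no theorem of that paper is needed. The recovery of $a$ is a concrete instance of Hrushovski's principle that a field which is not foreign to a set is internal to it (see \cite{Wag}). Defining Frobenius powers by means of Frobenius-invariant Galois data is familiar in the study of Hilbert's tenth problem for function fields, where it goes back to Pheidas \cite{Phe}; see also \cite{ES}.

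In Section \ref{sec: Galois} we apply the chain condition and obtain parts (2) and (3) of Theorem \ref{thm: main}. In Section \ref{sec: Brauer} we deduce part (1) and Corollary \ref{cor: division}. Away from $p$ this follows the method of \cite{PSW}. At $p$ we give a separate elementary argument, which covers imperfect fields.

\section{Preliminaries and some lemmas on generic elements}\label{sec: prelim}

\subsection{Notation}
We fix a complete simple theory $T$ with monster model $\MM$ and work in $T^{\eq}$. We also fix a small model $M$ and an infinite field $K$ of characteristic $p>0$ definable over $M$. From now on $K$ denotes the set of points in $\MM$, and the field in Theorem \ref{thm: main} is $K(M)$. Every finite extension of $K$ is definable, and every finite extension of $K(M)$ is the set of $M$-points of an $M$-definable field. So whatever is proved for $K$ applies to its finite extensions.

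For a tuple $b$ from $K$ and a power $q$ of $p$, the tuple $b^q$ is computed coordinatewise. We write $F^{\times m}$ for the group of $m$-th powers in $F^\times$, and $\wp(x)=x^p-x$.

We use freely the basic properties of forking independence $\ind$ in simple theories, including the equivalence of forking and dividing \cite{Kim, KP, Wag}. In particular we need the following.

\begin{fact}\label{fac: simple}
\begin{enumerate}
\item (Kim's lemma) If $(c_i)_{i<\omega}$ is a Morley sequence over $M$ which is indiscernible over $Ma$, then $c_0\ind_M a$.
\item (Independence theorem) Suppose that $x\ind_M y$, $z_1\ind_M x$, $z_2\ind_M y$ and $z_1\equiv_M z_2$. Then there is $z$ with $z\equiv_{Mx}z_1$ and $z\equiv_{My}z_2$.
\item No uniformly definable family of sets contains an infinite strictly decreasing chain.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite{KSW}}]\label{fac: KSW}
If $F$ is a field of characteristic $p$ definable in a simple theory, then $F/\wp(F)$ is finite. Equivalently, $F$ has finitely many cyclic extensions of degree $p$.
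\end{fact}

\subsection{Generic elements and sparse sets}
Genericity will always refer to addition. Let $A\supseteq M$ be small, and let $V$ be a subgroup of $(K^n,+)$ which is type-definable over $A$. An element $g\in V$ is \emph{generic in $V$ over $A$} if $g+h\ind_A h$ for every $h\in V$ with $g\ind_A h$.

\begin{fact}[{\cite{Pil}, \cite[Chapter 4]{Wag}}]\label{fac: generic}
Let $V$ and $W$ be as above.
\begin{enumerate}
\item Generic elements over $A$ exist. For $B\supseteq A$, an element $g$ is generic over $B$ if and only if it is generic over $A$ and $g\ind_A B$.
\item Genericity over $A$ is preserved by $A$-definable isomorphisms of groups and by translation by elements of $V$ definable over $A$.
\item A pair $(g,h)$ is generic in $V\times W$ over $A$ if and only if $g$ is generic in $V$ over $A$ and $h$ is generic in $W$ over $Ag$.
\item If $V$ is infinite, an element generic over $A$ is not algebraic over $A$.
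\end{enumerate}
\end{fact}

\begin{defn}
An $A$-definable set $X\subseteq K^n$ is \emph{sparse in $V$} if there is an $A$-indiscernible sequence $(h_i)_{i<\omega}$ in $V$ such that $V\cap\bigcap_{i<\omega}(h_i+X)=\emptyset$.
\end{defn}

For $V=K^n$ this agrees with the definition in the introduction, by Ramsey's theorem and compactness. In particular, an $M$-definable set $X$ is sparse in $K^n$ if and only if $X(M)$ is a sparse subset of $K(M)^n$. The next lemma is standard, and we include the proof.

\begin{lemma}\label{lem: sparse}
\begin{enumerate}
\item An $A$-definable set contains an element generic in $V$ over $A$ if and only if it is not sparse in $V$.
\item An element of $V$ is generic over $A$ if and only if it lies in no $A$-definable set which is sparse in $V$. Hence the set of such elements is type-definable over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be type-definable over $A$. We show that $X$ contains a generic element of $V$ if and only if $V\cap(h+X)$ does not divide over $A$ for any $h\in V$.

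Suppose that $g\in X$ is generic and $h\in V$. Moving $g$ over $A$, we may assume $g\ind_A h$. Then $g+h\ind_A h$, so $V\cap(h+X)$ does not divide over $A$. Conversely, take $h$ generic over $A$. If $V\cap (h+X)$ does not divide over $A$, it contains some $y$ with $y\ind_A h$. Then $h$ is generic over $Ay$, and so is $y-h\in X$.

For definable $X$ this is (1). For (2), let $X$ be the set of realizations of a complete type. By compactness, if $V\cap(h+X)$ divides, then the same holds for some definable set containing $X$.
\end{proof}

\subsection{The largest perfect subfield}
Let $K_j:=\{x^{p^j}:x\in K\}$ and $k:=\bigcap_{j<\omega}K_j$. Then $k$ is a subfield, type-definable over $M$, and it is infinite by saturation. The Frobenius map is a definable automorphism of $k$. By Fact \ref{fac: generic}(2), if $b$ is generic in $k^n$ over $M$, then so is $b^q$ for every power $q$ of $p$.

\begin{lemma}\label{lem: limit}
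Let $b$ be generic in $K^n$ over $M$, and let $b'$ realize the limit of the types $\tp(b^{p^j}/M)$ along a non-principal ultrafilter on $\omega$. Then $b'$ is generic in $k^n$ over $M$.
\end{lemma}

\begin{proof}
Clearly $b'\in k^n$. Suppose that $b'$ lies in an $M$-definable set $X$ which is sparse in $k^n$, as witnessed by $(h_i)_{i<\omega}$. By compactness, $K_j^n\cap\bigcap_i(h_i+X)=\emptyset$ for all large $j$. As $h_i\in K_j^n$, the set $X$ is sparse in $K_j^n$ for all large $j$. But $b^{p^j}$ is generic in $K_j^n$ over $M$ by Fact \ref{fac: generic}(2), and it lies in $X$ for infinitely many $j$. This contradicts Lemma \ref{lem: sparse}.
\end{proof}

\section{Defining the powers of Frobenius}\label{sec: Frob}

\begin{defn}
Let $F$ be a definable field of characteristic $p$. The powers of Frobenius are \emph{uniformly definable on $F$} if there is a formula $\varphi(x,x';y)$ such that, for every power $q$ of $p$, some instance of $\varphi$ defines the graph of the map $x\mapsto x^q$ on $F$.
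\end{defn}

The goal of this section is the following statement.

\begin{prop}\label{prop: Frobenius}
Let $E$ be an $M$-definable equivalence relation on $K^n$ such that $b\,E\,b^p$ for all $b\in K^n$. Suppose that some tuple generic in $K^n$ over $M$ is not $E$-equivalent to any tuple from $M$. Then the powers of Frobenius are uniformly definable on $K$.
\end{prop}

\begin{proof}
Write $[u]$ for the $E$-class of $u$, so that $[u^q]=[u]$ for every power $q$ of $p$. Let
$$Z:=\{u\in k^n : [u]\neq[e]\text{ for all }e\in K(M)^n\},$$
a set type-definable over $M$. If $b$ is as in the hypothesis, then no $b^{p^j}$ is equivalent to a tuple from $M$, so the tuple $b'$ of Lemma \ref{lem: limit} belongs to $Z$. Thus
\begin{equation}\label{eq: Z generic}
Z\text{ contains an element generic in }k^n\text{ over }M.
\end{equation}
Moreover,
\begin{equation}\label{eq: Z indep}
\text{if }u\in Z\text{ and }u\ind_M u',\text{ then }[u]\neq[u'].
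\end{equation}
Indeed, otherwise the imaginary $[u]$ would be independent from itself over $M$, hence definable over $M$, and the class would contain a tuple from $M$.

We first show that a scalar $a$ is determined by the classes of the points $z_i+aw_i$ on finitely many generic lines. Below, $z_i$ and $w_i$ are $n$-tuples.

\begin{claim}\label{cla: separation}
There are $d,m<\omega$ and a finite set $C$ of classes of tuples from $M$ with the following property. If $(z_i,w_i)_{i<d}$ is generic in $k^{2nd}$ over $M$, and $a,a'\in K_m$ satisfy
$$[z_i+aw_i]=[z_i+a'w_i]\notin C\quad\text{for all }i<d,$$
then $a=a'$.
\end{claim}

\begin{proof}
Suppose not. Genericity over $M$ is type-definable by Lemma \ref{lem: sparse}(2). So by compactness there are distinct $a,a'\in k$ and a sequence $(z_i,w_i)_{i<\omega}$ such that:
\begin{itemize}
\item for every $d$, the tuple $(z_i,w_i)_{i<d}$ is generic in $k^{2nd}$ over $M$;
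\item for every $i$, we have $z_i+aw_i\in Z$ and $[z_i+aw_i]=[z_i+a'w_i]$.
\end{itemize}
Both conditions are type-definable over $Maa'$. They pass to subsequences, the first one by Fact \ref{fac: generic}(1) and (3). By Ramsey's theorem and compactness, we may therefore assume that the sequence is indiscernible over $Maa'$.

By the first condition it is then a Morley sequence over $M$. Kim's lemma gives $(z_0,w_0)\ind_M aa'$, so $(z_0,w_0)$ is generic in $k^{2n}$ over $Maa'$. Since $a\neq a'$, the map
$$(z,w)\longmapsto(z+aw,\ z+a'w)$$
is an automorphism of $k^{2n}$ definable over $aa'$. Hence $(z_0+aw_0,\,z_0+a'w_0)$ is generic over $M$, and its two components are independent over $M$. This contradicts \eqref{eq: Z indep}.
\end{proof}

Fix $d,m,C$ as in Claim \ref{cla: separation}, and let $a_0$ be generic in $k$ over $M$. By \eqref{eq: Z generic} and Fact \ref{fac: generic}, taking non-forking extensions one at a time, we find a tuple $(u_i,w_i)_{i<d}$ generic in $k^{2nd}$ over $Ma_0$ with $u_i\in Z$ for all $i$. Put $z_i:=u_i-a_0w_i$. Then $(z_i,w_i)_{i<d}$ is again generic over $Ma_0$. By symmetry, $a_0$ is generic in $k$ over $B:=M\cup\{z_i,w_i:i<d\}$. The $B$-definable set
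$$S:=\{a\in K_m:[z_i+aw_i]\notin C\text{ for all }i<d\}$$
contains $a_0$. We now define the powers of Frobenius on $S$.

\begin{claim}\label{cla: on S}
Let $q$ be a power of $p$ and $a\in S$. Then $a^q$ is the only $a'\in K_m$ such that
\begin{equation}\label{eq: graph}
[z_i^q+a'w_i^q]=[z_i+aw_i]\quad\text{for all }i<d.
\end{equation}
\end{claim}

\begin{proof}
We have $z_i^q+a^qw_i^q=(z_i+aw_i)^q$, so $a^q$ satisfies \eqref{eq: graph}. If $a'\in K_m$ also does, then
$$[z_i^q+a^qw_i^q]=[z_i^q+a'w_i^q]\notin C\quad\text{for all }i<d.$$
The tuple $(z_i^q,w_i^q)_{i<d}$ is generic in $k^{2nd}$ over $M$. So $a'=a^q$ by Claim \ref{cla: separation}.
\end{proof}

In \eqref{eq: graph} the exponent $q$ enters only through the parameter $y_q:=(z_i^q,w_i^q)_{i<d}$. Thus there is one formula $\psi(a,a';y)$ over $B$ such that, for every $q$, the formula $\psi(a,a';y_q)$ defines the graph of $a\mapsto a^q$ on $S$. It remains to pass from $S$ to $K$.

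\begin{claim}\label{cla: ratios}
There is $r<\omega$ such that every element of $K_r$ has the form $(s-t)/(s'-t')$ with $s,t,s',t'\in S$ and $s'\neq t'$.
\end{claim}

\begin{proof}
The set of such quotients is definable, so by compactness it is enough to show that it contains $k$. Let $\lambda\in k$. Choose $(s,s')$ generic in $k^2$ over $B\lambda$ such that both $s$ and $s'$ realize $\tp(a_0/B)$. In particular $s,s'\in S$. Let $v:=s-\lambda s'$. The pair $(v,s')$ is generic over $B\lambda$, so $s'$ is not algebraic over $B\lambda v$. Hence there is $(t,t')\equiv_{B\lambda v}(s,s')$ with $t'\neq s'$. Then $t,t'\in S$ and $t-\lambda t'=v=s-\lambda s'$, which gives $\lambda=(s-t)/(s'-t')$.
\end{proof}

Finally, let $x,x'\in K$. By Claim \ref{cla: ratios} and injectivity of the Frobenius map, we have $x'=x^q$ if and only if there are $s,t,s',t'\in S$ with $s'\neq t'$ such that
$$x^{p^r}=\frac{s-t}{s'-t'}\qquad\text{and}\qquad (x')^{p^r}=\frac{s^q-t^q}{(s')^q-(t')^q}.$$
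Here $r$ is fixed, and the four $q$-th powers are defined by $\psi(\cdot,\cdot\,;y_q)$. So this condition is an instance of a formula that does not depend on $q$.
\end{proof}

\section{Galois extensions of simple fields}\label{sec: Galois}

In this section we prove the following theorem, and deduce parts (2) and (3) of Theorem \ref{thm: main} from it.

\begin{theorem}\label{thm: generic splitting}
Let $P(Y;x)\in\F_p[x_1,\ldots,x_n][Y]$ be monic in $Y$. There is a finite Galois extension $L$ of $K(M)$ such that $P(Y;b)$ splits in the compositum $LK$ whenever $b$ is generic in $K^n$ over $M$ and $P(Y;b)$ is separable.
\end{theorem}

\subsection{A chain condition for the groups of $(q-1)$-th powers}
Uniform definability of the powers of Frobenius leaves very little room for Kummer extensions.

\begin{lemma}\label{lem: chain}
Suppose that the powers of Frobenius are uniformly definable on $K$. Then $F^\times/F^{\times\ell}$ is cyclic for every finite extension $F$ of $K$ and every prime $\ell\neq p$.
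\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_r$ be a basis of $F$ over $K$. We have $(\sum_i\lambda_ie_i)^q=\sum_i\lambda_i^qe_i^q$. Using the coordinates of the $e_i^q$ as additional parameters, we see that the powers of Frobenius are uniformly definable on $F$. Hence the groups
$$F^{\times(q-1)}=\{x^q/x:x\in F^\times\}$$
belong to a uniformly definable family.

Let $N_j:=p^{j!}-1$. Then $N_j$ divides $N_{j+1}$, so the groups $F^{\times N_j}$ form a decreasing chain. By Fact \ref{fac: simple}(3) this chain is constant from some $j$ on. Put $N:=N_j$. Since $N\ell$ is prime to $p$, it divides $N_i$ for all large $i$. Therefore $F^{\times N}=F^{\times N_i}\subseteq F^{\times N\ell}$.

Given $x\in F^\times$, we can thus write $x^N=y^{N\ell}$ with $y\in F^\times$, and $x/y^\ell$ is an $N$-th root of unity. So $F^\times/F^{\times\ell}$ is a quotient of the cyclic group of $N$-th roots of unity in $F$.
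\end{proof}

\begin{lemma}\label{lem: profinite}
Let $G$ be a profinite group. Assume that every open subgroup of $G$ has finitely many open normal subgroups of index $p$, and that no open subgroup of $G$ has a quotient $(\Z/\ell\Z)^2$ with $\ell\neq p$ prime. Then $G$ has finitely many open subgroups of each index.
\end{lemma}

\begin{proof}
Suppose not. Passing to normal cores, we find an open subgroup $U$ and an integer $n$ such that $U$ has infinitely many proper open normal subgroups of index at most $n$. Choose such a pair with $n$ minimal.

Each of these subgroups lies in a maximal open normal subgroup of $U$. If infinitely many of them were contained in the same one, they would have index at most $n/2$ in it, contrary to minimality. So $U$ has infinitely many maximal open normal subgroups of index at most $n$. Infinitely many of these have quotient isomorphic to the same finite simple group $\Sigma$.

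By the first assumption $\Sigma\not\cong\Z/p\Z$, so some prime $\ell\neq p$ divides $|\Sigma|$. Two distinct maximal normal subgroups with quotient $\Sigma$ give a surjection $U\to\Sigma\times\Sigma$. The preimage of a subgroup $(\Z/\ell\Z)^2\leq\Sigma\times\Sigma$ is open in $G$, contradicting the second assumption.
\end{proof}

\begin{cor}\label{cor: Frob bounded}
If the powers of Frobenius are uniformly definable on $K$, then $K$ is bounded.
\end{cor}

\begin{proof}
We apply Lemma \ref{lem: profinite} to the absolute Galois group of $K$. The first assumption is Fact \ref{fac: KSW}. Suppose that a finite separable extension $F$ of $K$ has a Galois extension with group $(\Z/\ell\Z)^2$, where $\ell\neq p$. The degree of $F':=F(\mu_\ell)$ over $F$ is prime to $\ell$, so $F'$ also has such an extension. By Kummer theory $F'^{\times}/F'^{\times\ell}$ is not cyclic, contradicting Lemma \ref{lem: chain}.
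\end{proof}

\subsection{Proof of Theorem \ref{thm: generic splitting}}
For $b,b'\in K^n$, let $b\,E\,b'$ hold if $P(Y;b)$ and $P(Y;b')$ are both inseparable, or are both separable and have the same splitting field over $K$. Splitting fields of these polynomials have degree at most $(\deg_YP)!$, so $E$ is a definable equivalence relation.

Since $P$ has coefficients in $\F_p$, the roots of $P(Y;b^p)$ are the $p$-th powers of the roots of $P(Y;b)$, with the same multiplicities. Also $K(\alpha^p)=K(\alpha)$ whenever $\alpha$ is separable over $K$. Hence $b\,E\,b^p$ for all $b$.

Suppose that some $b$ generic over $M$ is not equivalent to a tuple from $M$. By Proposition \ref{prop: Frobenius} and Corollary \ref{cor: Frob bounded}, the field $K$ is bounded. Then $E$ has finitely many classes, and each of them meets the model $M$. This is a contradiction.

So every generic tuple is equivalent to a tuple from $M$. By Lemma \ref{lem: sparse}(2) and compactness, there are $b_1,\ldots,b_r\in K(M)^n$ such that every generic tuple is equivalent to one of them. Take for $L$ the compositum of the splitting fields over $K(M)$ of those $P(Y;b_i)$ which are separable. \qed

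\subsection{Proof of Theorem \ref{thm: main}(2) and (3)}
For (3), apply Theorem \ref{thm: generic splitting} to $P=Y^n+x_1Y^{n-1}+\dots+x_n$. The set of $b$ such that $P(Y;b)$ is separable and does not split in $LK$ is $M$-definable and contains no generic element. It is sparse by Lemma \ref{lem: sparse}(1), and hence so is its set of $M$-points.

For (2), let $m$ be prime to $p$ and apply Theorem \ref{thm: generic splitting} to $P=Y^m-x$. Put $L':=LK$. Given $a\in K^\times$, choose $b$ generic in $K$ over $Ma$. Then $b$ and $ab$ are both non-zero and generic over $M$, so both are $m$-th powers in $L'$. Hence $K^\times\subseteq L'^{\times m}$. Sending the class of $\alpha^m\in K^\times$ to the cocycle $\sigma\mapsto\sigma(\alpha)/\alpha$ embeds $K^\times/K^{\times m}$ into the finite group $H^1(\Gal(L'/K),\mu_m(L'))$. So $K^\times/K^{\times m}$ is finite, and the same holds for $K(M)$.

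This applies to all finite extensions of $K(M)$. Let $F$ be one of them and let $\ell$ be a prime. Then $F$ has finitely many cyclic extensions of degree $\ell$. For $\ell=p$ this is Fact \ref{fac: KSW}. For $\ell\neq p$, each such extension lies in one of the finitely many Kummer extensions of $F(\mu_\ell)$ of degree $\ell$. Finally, a non-trivial solvable Galois extension of $F$ contains a cyclic extension of $F$ of prime degree, over which it is again Galois and solvable. We conclude by induction on the degree. \qed

\begin{remark}\label{rem: gap}
Theorem \ref{thm: main} does not exclude infinitely many non-solvable extensions of the same degree, each of which arises only from a sparse set of polynomials. Boundedness also does not follow formally from part (2), by an example of Fehm and Jahnke \cite{FJ}. By part (3), it would follow in characteristic $p$ from a positive answer to the next question.
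\end{remark}

\begin{problem}
Let $F/K$ be a separable extension of degree $n$ of an infinite simple field. Is the set of minimal polynomials of the generators of $F$ over $K$ necessarily non-sparse in $K^n$?
\end{problem}

\section{Brauer groups and division rings}\label{sec: Brauer}

We show that the norm map of a cyclic extension of prime degree is surjective, treating Kummer and Artin--Schreier extensions separately.

\subsection{Norms from Kummer extensions}
The following lemma is essentially contained in \cite{PSW}. We give a proof to make clear that it needs only simplicity.

\begin{lemma}\label{lem: cosets}
Let $H\leq K^\times$ be an $M$-definable subgroup of finite index. Then $K^\times\subseteq C_1+C_2$ for any two cosets $C_1,C_2$ of $H$.
\end{lemma}

\begin{proof}
Choose coset representatives $m_1,\ldots,m_r\in K(M)$. In particular every coset is $M$-definable. Let $(g_j)_{j<\omega}$ be a Morley sequence over $M$ of generic elements of $K$. The differences $g_{j+1}-g_j$ are non-zero and have the same type over $M$, so they lie in a single coset $C_0$. Put
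$$w:=\sum_{i=1}^r m_ig_{2i},\qquad w_i:=w+m_i(g_{2i+1}-g_{2i})\quad(1\leq i\leq r),$$
and let $\pi:=\tp(w/M)$. By indiscernibility each $w_i$ realizes $\pi$. As $w$ and $w_i$ are given by linearly independent linear forms over $K(M)$ in a generic tuple, Fact \ref{fac: generic} gives $w\ind_M w_i$. Also $w_i-w\in m_iC_0$. Thus for every coset $C$ there are independent realizations $x,y$ of $\pi$ with $y-x\in C$.

Let $C_3$ be any coset. Take independent $x,y\models\pi$ with $y-x\in C_1$. By homogeneity there are $z_1,z_2\models\pi$ such that
$$z_1\ind_M x,\quad z_1-x\in C_3,\qquad z_2\ind_M y,\quad z_2-y\in C_2.$$
The independence theorem gives $z$ with $z-x\in C_3$ and $z-y\in C_2$. Since $z-x=(y-x)+(z-y)$, the coset $C_3$ meets $C_1+C_2$. This sum is invariant under multiplication by $H$, so it contains $C_3$.
\end{proof}

\begin{cor}\label{cor: Kummer norm}
Let $F$ be a finite extension of $K(M)$ containing $\mu_\ell$, where $\ell\neq p$ is prime, and let $F'/F$ be cyclic of degree $\ell$. Then the norm $F'^\times\to F^\times$ is surjective.
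\end{cor}

\begin{proof}
We may assume $F=K(M)$. Write $F'=F(\theta)$ with $\theta^\ell=a\in F$. The norm of $x-y\theta$ is $x^\ell-ay^\ell$. By Theorem \ref{thm: main}(2), the group $H=K^{\times\ell}$ has finite index in $K^\times$. By Lemma \ref{lem: cosets} applied to $H$ and $-aH$, every element of $K^\times$ has the form $x^\ell-ay^\ell$. The same then holds in $K(M)$.
\end{proof}

\subsection{Norms from Artin--Schreier extensions}
Here no model theory is needed beyond Fact \ref{fac: KSW}.

\begin{lemma}\label{lem: AS norm}
Let $F$ be an infinite field of characteristic $p$ such that $F/\wp(F)$ is finite, and let $F'/F$ be cyclic of degree $p$. Then the norm $F'^\times\to F^\times$ is surjective.
\end{lemma}

\begin{proof}
Let $A:=\wp(F)$, and write $F'=F(\theta)$ with $\wp(\theta)=a\in F\setminus A$. For $x\in F$ the norm of $x-\theta$ is $\wp(x)-a$. So $u-a$ is a non-zero norm for every $u\in A$.

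Let $\lambda\in F^\times$ satisfy $A+\lambda A=F$. Then $a-\lambda a=u-\lambda u'$ for some $u,u'\in A$. Hence $\lambda=(u-a)/(u'-a)$ is a norm.

Now suppose $A+\lambda A\neq F$. Then there is a non-zero additive map $\chi:F\to\F_p$ vanishing on $A+\lambda A$. Both $\chi$ and $\chi'(x):=\chi(\lambda x)$ factor through the finite group $F/A$, so there are only finitely many possible pairs $(\chi,\chi')$. Each pair determines $\lambda$: if $\chi(\lambda x)=\chi(\lambda'x)$ for all $x$, then $\chi$ vanishes on $(\lambda-\lambda')F$, and so $\lambda=\lambda'$.

Therefore the group of norms is cofinite in the infinite group $F^\times$, and must be all of it.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}(1) and Corollary \ref{cor: division}}
Let $F$ be a finite extension of $K(M)$, and let $\alpha\in\Br(F)$ have order a power of a prime $\ell$. Choose a finite Galois extension $L/F$ which splits $\alpha$ and which contains $\mu_\ell$ if $\ell\neq p$. Let $F_0$ be the fixed field of a Sylow $\ell$-subgroup of $\Gal(L/F)$. If $\ell\neq p$, then $[F_0(\mu_\ell):F_0]$ is a power of $\ell$ dividing $\ell-1$, so $\mu_\ell\subseteq F_0$.

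There is a tower $F_0\subset F_1\subset\dots\subset F_r=L$ of cyclic extensions of degree $\ell$. The kernel of $\Br(F_i)\to\Br(F_{i+1})$ is isomorphic to $F_i^\times$ modulo the norms from $F_{i+1}$. It is trivial by Corollary \ref{cor: Kummer norm} if $\ell\neq p$, and by Fact \ref{fac: KSW} and Lemma \ref{lem: AS norm} if $\ell=p$. So $\alpha$ is split by $F_0$. As $[F_0:F]$ is prime to $\ell$, we get $\alpha=0$. Thus $\Br(F)=0$.

Since this holds for every finite extension of $K(M)$, its absolute Galois group has cohomological dimension at most $1$ \cite[II.3.1]{Ser}, that is, it is projective \cite[I.5.9]{Ser}. This completes the proof of Theorem \ref{thm: main}.

Finally, let $D$ be a simple division ring of positive characteristic, with center $F$. By Milliet's theorem \cite{Mil}, $D$ has finite dimension over $F$. If $F$ is finite, then $D$ is commutative by Wedderburn's theorem. Otherwise $F$ is an infinite definable field, so $\Br(F)=0$ by Theorem \ref{thm: main}(1), and $D=F$. \qed

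\begin{remark}
Fact \ref{fac: KSW} holds for all fields definable in $\mathrm{NTP}_2$ theories \cite{CKS}. The case $\ell=p$ of the argument above therefore shows that the Brauer group of an $\mathrm{NTP}_2$ field of characteristic $p$ has no $p$-torsion.
\end{remark}

\begin{remark}
Claim \ref{cla: separation}, with $K$ in place of $k$ and $K_m$, holds in any characteristic, and so does Lemma \ref{lem: cosets}. What is missing in characteristic $0$ is an infinite supply of field endomorphisms preserving all splitting fields. Our method leaves Problem \ref{prob: main} open in that case.
\end{remark}

\end{document}
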